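\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\RM}{\mathrm{RM}}

\subjclass[2020]{14P10, 11E10, 12D15, 94B05}

\keywords{semialgebraic set, basic open set, $t$-invariant, separating family, stability index, real place, Pfister form, Reed--Muller code, decision tree}

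\title[Semialgebraic Sets and Reed--Muller Codes]{Semialgebraic Sets and Reed--Muller Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Br\"ocker showed that every open semialgebraic subset of a $d$-dimensional real variety is a union of at most $t(d)$ basic open sets, where $t(d)$ depends only on $d$. The classical bound on $t(d)$ is doubly exponential. We determine $t(d)$ up to a constant factor: $2^{d-2}\leqslant t(d)<2^{d+1}$, over every real closed field. We also show that the number of polynomials needed to describe an arbitrary semialgebraic set is of order $2^d$, and that membership in any such set can be decided by $d+2$ adaptive sign tests. The proofs use real places, and can be interpreted in a real version of the dictionary of Huang, Ofek and Reichstein between quadratic forms and Reed--Muller codes. In this version orderings become coordinates, field elements become first-order codewords, and basic sets become affine flats.
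\end{abstract}

\maketitle

\section{Introduction}

Two counting problems arise when one tries to describe a semialgebraic set economically. Let $R$ be a real closed field and let $V\subset R^n$ be an algebraic set of dimension $d\geqslant 1$. A subset of $V$ is \emph{basic open} if it has the form
\[
 \{x\in V \mid f_1(x)>0,\dots,f_k(x)>0\}
\]
for some polynomials $f_1,\dots,f_k$. It is \emph{basic closed} if it has this form with $\geqslant$ in place of $>$. The first problem asks how many inequalities are needed for a basic open set. It was solved by Br\"ocker and Scheiderer \cite{Bro91,Sch89}: $d$ always suffice. The second problem asks how many basic sets, or how many polynomials, are needed for a set that is not basic. Define
\begin{itemize}
\item $t(V)$ as the least $t$ such that every open semialgebraic subset of $V$ is a union of at most $t$ basic open sets,
\item $\bar t(V)$ in the same way, for closed semialgebraic sets and basic closed sets, and
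\item $p(V)$ as the least $p$ such that every semialgebraic subset of $V$ is a Boolean combination of sign conditions on at most $p$ polynomials.
\end{itemize}
Br\"ocker proved that these invariants are bounded in terms of $d$; see \cite{Bro84,Bro91} and the monographs \cite{ABR96,Mar96}. His method represents a multiple of the indicator function of the set as the signature of a quadratic form, and then bounds the dimension of the form. It gives $p(V)=O(4^d)$ and $t(V)\leqslant\tau(1)+\dots+\tau(d)$, where $\tau(1)=1$, $\tau(2)=2$ and
\begin{equation}\label{e.tau}
 \tau(s)=\binom{4^{s-1}-2^{s-1}+1}{2\cdot 4^{s-2}-2^{s-2}+1}\qquad (s\geqslant 3).
\end{equation}
For $d=3$ this reads $t(V)\leqslant 1719$, and in general the bound is doubly exponential in $d$. To our knowledge it has not been improved, and the true rates of growth of $t$ and $p$ have remained open. In this paper we determine both.

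\begin{theorem}\label{thm:main}
Let $R$ be a real closed field and $V\subset R^n$ an algebraic set of dimension $d$. Then
\[
 t(V)\leqslant 2^{d+1}-1,\qquad p(V)\leqslant 2^{d+2}-3,\qquad \bar t(V)\leqslant 2^{d(d+1)/2}.
\]
On the other hand, for every $d\geqslant 2$,
\[
 t(R^d)\geqslant 2^{d-2},\qquad p(R^d)\geqslant 2^{d-1},\qquad \bar t(R^d)\geqslant 2^{d-2}.
\]
\end{theorem}

Thus the largest values of $t$ and $p$ in dimension $d$ are known to within a factor of $8$. For $d=3$ the bound $1719$ drops to $15$. For $\bar t$ we do not obtain matching bounds, though our upper bound is far smaller than the bound $d^{\,t(V)}$ that results from taking complements.

The upper bounds come from a statement about decision trees. By a \emph{decision tree} we mean a finite binary tree whose internal nodes carry tests ``is $f(x)>0$?'', with $f$ a polynomial, and whose leaves are marked ``accept'' or ``reject''.

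\begin{theorem}\label{thm:tree} {\rm(Theorem~\ref{thm:tree-variety} and Proposition~\ref{prop:depth})}
Membership in any semialgebraic subset of a $d$-dimensional algebraic set can be decided by a decision tree of depth at most $d+2$. The positive orthant in $R^d$ requires depth $d$.
\end{theorem}

The depth of such a tree is a measure of branching, in the spirit of Smale's topological complexity \cite{Sma87}. Grigoriev \cite{Gri00} showed that the signs of a given family of polynomials can all be found in depth logarithmic in the number of sign vectors that occur. The bound in Theorem~\ref{thm:tree} does not depend on the polynomials defining the set.

Our setting has a parallel in a recent paper of Huang, Ofek and Reichstein \cite{HOR26}. They view the Witt ring of $\C((t_1))\cdots((t_m))$ as the group algebra of $\F_2^m$, and the powers of its fundamental ideal as Reed--Muller codes. Pfister forms then become indicator functions of subspaces. Pfister numbers count the subspaces needed to write a codeword as a sum, and can be bounded from below by counting. In Section~\ref{sec:dictionary} we set up the corresponding dictionary for the orderings of a real field that share a real place. The model case is $\R((t_1))\cdots((t_m))$. The dictionary translates:
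\begin{itemize}
\item orderings into points of $\F_2^m$,
\item field elements into words of the first-order Reed--Muller code $\RM(m,1)$,
\item basic sets, or equivalently supports of Pfister forms, into affine flats, and
\item the $t$-invariant into the number of flats needed to write a set as a union.
\end{itemize}
At a single place, $m$ well-chosen words separate all points. The difficulty is to choose field elements that do this at all places at once. We overcome it in Section~\ref{sec:rank}, using a weighted product resembling the product $\prod(1+X_b)$ that represents a Pfister form in the group algebra. The result applies to arbitrary real fields.

\begin{theorem}\label{thm:field} {\rm(Corollary~\ref{cor:field})}
Let $F$ be a formally real field of finite stability index $s$. Every constructible set of orderings of $F$ is a disjoint union of at most $2^s$ basic sets.
\end{theorem}

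The classical bound in this setting is the number $\tau(s)$ of~\eqref{e.tau}.

Several of our ingredients are old. The dictionary is a reformulation of the Baer--Krull theorem and belongs to the theory of fans \cite{Lam83}. The bounded elements $x/(1+x^2)$ and the use of Weierstrass approximation in Lemma~\ref{lem:rank-zero} come from the theory of real places; see \cite{Dub70} and \cite[Section 9]{Lam83}. Passing from function fields to varieties by the \L ojasiewicz inequality is a standard step in this subject \cite{ABR96}. The lower bound on $p$ is a count of a familiar kind, and we claim no novelty for it. The main new step is Proposition~\ref{prop:key}.

We should stress that we count polynomials and make no attempt to control their degrees. Theorem~\ref{thm:tree} therefore says nothing about the cost of arithmetic operations in deciding membership.

\section{Background}\label{sec:background}

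\subsection{Orderings}
Let $F$ be a formally real field and $\X_F$ its set of orderings. For $\alpha\in\X_F$ we write $\sgn_\alpha$ and $|\cdot|_\alpha$ for the sign and the absolute value. For $\Sigma\subset F^\times$ put
\[
 H(\Sigma)=\{\alpha\in\X_F\mid \sgn_\alpha(f)=1\text{ for all }f\in\Sigma\}.
\]
The sets $H(f_1,\dots,f_k)$ are called \emph{basic}, and their Boolean combinations are called \emph{constructible}. The basic sets generate the Harrison topology, in which $\X_F$ is compact and every $H(\Sigma)$ is closed. The \emph{stability index} $\st(F)$ is the least $s$ such that every nonempty basic set is of the form $H(f_1,\dots,f_s)$. We refer to \cite{Lam83} for this material.

\subsection{Real places}
For $\alpha\in\X_F$, the elements $x$ such that $|x|_\alpha\leqslant L$ for some integer $L$ form a valuation ring $\mathcal O_\alpha$. Let $v_\alpha\colon F^\times\to\Gamma_\alpha$ be its valuation. Taking standard parts gives a ring homomorphism $\lambda_\alpha\colon\mathcal O_\alpha\to\R$, the \emph{real place} of $\alpha$. We call $x$ a \emph{unit at $\alpha$} if $v_\alpha(x)=0$. In that case $\lambda_\alpha(x)$ is nonzero and has sign $\sgn_\alpha(x)$.

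We will use two elementary facts repeatedly. First,
\begin{equation}\label{e.same-sign}
 v_\alpha(x_1+\dots+x_k)=\min_i v_\alpha(x_i)\quad\text{if $x_1,\dots,x_k\in F^\times$ have the same sign at $\alpha$.}
\end{equation}
Indeed, the absolute value of the sum lies between $\max_i|x_i|_\alpha$ and $k\max_i|x_i|_\alpha$. Second, $x$ is a unit at $\alpha$ if and only if $1/L<|x|_\alpha<L$ for some integer $L$. Hence the set of orderings at which $x$ is a unit is open, and one value of $L$ works on any compact subset of it.

Let $[\alpha]$ denote the set of orderings with the same real place as $\alpha$. The following is a special case of \cite[Theorem 10.1.10]{BCR98}.

\begin{theorem}[Baer--Krull]\label{thm:BK}
There is a bijection $\beta\mapsto\chi_\beta$ from $[\alpha]$ to $\Hom(\Gamma_\alpha,\F_2)$ such that
$\sgn_\beta(f)=\sgn_\alpha(f)\,(-1)^{\chi_\beta(v_\alpha(f))}$ for all $f\in F^\times$.
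\end{theorem}

\subsection{Semialgebraic sets}
Let $V\subset R^n$ be an algebraic set, and let $R[V]$ be its ring of polynomial functions. The dimension of $V$ is the Krull dimension of $R[V]$, with $\dim\emptyset=-1$. If $V$ is irreducible, then the function field $R(V)$ is formally real, of transcendence degree $\dim V$ over $R$.

\begin{lemma}\label{lem:artin}
Let $V$ be irreducible and let $g_1,\dots,g_k\in R[V]$ be nonzero. If no ordering of $R(V)$ makes every $g_j$ positive, then the set of $x\in V$ at which every $g_j$ is positive lies in a proper algebraic subset of $V$.
\end{lemma}

\begin{proof}
By Artin--Schreier theory, $-1$ lies in the preordering generated by the $g_j$. Clearing denominators gives $-q^2=\sum_{e\in\{0,1\}^k}\sigma_e\,g_1^{e_1}\cdots g_k^{e_k}$, where $0\neq q\in R[V]$ and each $\sigma_e$ is a sum of squares in $R[V]$. So $q$ vanishes on the set in question.
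\end{proof}

\begin{theorem}[\L ojasiewicz inequality]\label{thm:Loj}
Let $A\subset R^n$ be a closed semialgebraic set, $h$ a nonnegative polynomial, and $\varphi\colon A\to R$ a nonnegative continuous semialgebraic function that vanishes on $A\cap\{h=0\}$. Then there are an odd integer $M\geqslant 1$ and a positive polynomial $q$ such that $\varphi^M\leqslant qh$ on $A$.
\end{theorem}

This is the combination of \cite[Theorem 2.6.6]{BCR98} and \cite[Proposition 2.6.2]{BCR98}. The first gives $\varphi^M=ch$ with $c$ continuous and semialgebraic, and multiplying by $\varphi$ if necessary makes $M$ odd. The second bounds $c$ by a polynomial.

\section{The dictionary}\label{sec:dictionary}

\subsection{The orderings at one place}
Recall that $\RM(m,1)$ is the code of affine functions $\F_2^m\to\F_2$. Fix $\alpha\in\X_F$ and set
\[
 m_\alpha=\dim_{\F_2}\Gamma_\alpha/2\Gamma_\alpha .
\]
We use Theorem~\ref{thm:BK} to identify $[\alpha]$ with the dual of $\Gamma_\alpha/2\Gamma_\alpha$, and we write $\bar v_\alpha(f)$ for the class of $v_\alpha(f)$ modulo $2\Gamma_\alpha$.

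\begin{proposition}\label{prop:dictionary}
Let $f,f_1,\dots,f_k\in F^\times$.
\begin{enumerate}[label=(\roman*)]
\item The sign of $f$, written additively, is an affine function on $[\alpha]$ with linear part $\bar v_\alpha(f)$. If $m_\alpha$ is finite, these functions form the code $\RM(m_\alpha,1)$.
\item The set $H(f_1,\dots,f_k)\cap[\alpha]$ is either empty or an affine flat. In the second case its direction space is the annihilator of $\bar v_\alpha(f_1),\dots,\bar v_\alpha(f_k)$.
\item The signature of the Pfister form $\langle 1,f_1\rangle\otimes\dots\otimes\langle 1,f_k\rangle$ is $2^k$ times the indicator function of $H(f_1,\dots,f_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) restates Theorem~\ref{thm:BK}; every affine function occurs because $v_\alpha$ is surjective and we may replace $f$ by $-f$. Part (ii) follows from (i). For (iii), the signature at $\beta$ is $\prod_i(1+\sgn_\beta(f_i))$.
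\end{proof}

\begin{corollary}\label{cor:m}
(a) We have $m_\alpha\leqslant\st(F)$.

\smallskip
(b) If $F$ has transcendence degree at most $d$ over a real closed field $R$, then $m_\alpha\leqslant d$.
\end{corollary}

\begin{proof}
(a) Suppose $\bar v_\alpha(f_1),\dots,\bar v_\alpha(f_m)$ are linearly independent, and change signs so that every $f_i$ is positive at $\alpha$. Then $H(f_1,\dots,f_m)$ meets $[\alpha]$ in a flat of codimension $m$. By Proposition~\ref{prop:dictionary}(ii), this flat cannot be cut out by fewer than $m$ inequalities.

(b) The group $\Delta=v_\alpha(R^\times)$ is divisible. Suppose $v_\alpha(f_1),\dots,v_\alpha(f_m)$ are independent modulo $2\Gamma_\alpha$. Any nontrivial relation $\sum n_iv_\alpha(f_i)\in\Delta$ could be divided by $2$ until some $n_i$ is odd, which is impossible since $\Delta\subset 2\Gamma_\alpha$. So distinct monomials in the $f_i$ have distinct values modulo $\Delta$. Hence the $f_i$ are algebraically independent over $R$, and $m\leqslant d$.
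\end{proof}

\subsection{The rank of a family of elements}\label{sect.rank}
Fix $g_1,\dots,g_N\in F^\times$ and put $G=\F_2^N$. For $c\in G$ let $g_c$ be the product of the $g_i$ with $c_i=1$. Thus $g_cg_{c'}$ equals $g_{c+c'}$ up to a square. Let $T\subset F^\times$ be a subgroup containing all squares, and let $Y=H(T)$. Note that $2\Gamma_\alpha\subset v_\alpha(T)$ for every $\alpha$.

\begin{definition}
For $\alpha\in Y$ set
\[
 U_\alpha=U_\alpha(T)=\{c\in G\mid v_\alpha(g_c)\in v_\alpha(T)\},\qquad \rk_T(\alpha)=N-\dim U_\alpha .
\]
We say that $T$ \emph{has rank at most $r$} if $\rk_T(\alpha)\leqslant r$ for all $\alpha\in Y$.
\end{definition}

The set $U_\alpha$ is a linear subspace of $G$. By Proposition~\ref{prop:dictionary}, it consists of those $c$ for which the word of $g_c$ is constant on the flat $Y\cap[\alpha]$. So the sign vectors of $(g_1,\dots,g_N)$ on $Y\cap[\alpha]$ form a flat of dimension $\rk_T(\alpha)$. Clearly $\rk_T(\alpha)\leqslant m_\alpha$.

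\begin{lemma}\label{lem:compact}
Suppose that $T$ has rank at most $r$. Then the sets
\[
 Z=\{\alpha\in Y\mid \rk_T(\alpha)=r\}\qquad\text{and}\qquad Z_c=\{\alpha\in Z\mid c\in U_\alpha\}\quad(c\in G)
\]
are compact.
\end{lemma}

\begin{proof}
We have $c\in U_\alpha$ if and only if $g_ct$ is a unit at $\alpha$ for some $t\in T$. This is an open condition on $\alpha$. Since $G$ is finite, each $\alpha\in Y$ has a neighborhood in $Y$ on which $U_\beta\supset U_\alpha$. It follows that $Y\setminus Z$ is open in $Y$, so $Z$ is compact. On $Z$ the dimension of $U_\alpha$ is constant, so $U_\alpha$ itself is locally constant there. Hence $Z_c$ is closed in $Z$.
\end{proof}

\section{Lowering the rank}\label{sec:rank}

We keep the notation of Section~\ref{sect.rank} and Lemma~\ref{lem:compact}. Our goal is the following proposition, which says that one sign test lowers the maximal rank on both branches.

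\begin{proposition}\label{prop:key}
Suppose that $T$ has rank at most $r$, where $r\geqslant 1$. Then there is an $f\in F^\times$ such that the subgroups $\langle T,f\rangle$ and $\langle T,-f\rangle$ both have rank at most $r-1$.
\end{proposition}

We begin by replacing the elements $g_c$ with bounded elements of the same sign.

\begin{lemma}\label{lem:y}
Suppose that $Y\neq\emptyset$ and that $T$ has rank at most $r$, where $r\geqslant 0$. Then there are elements $y_c\in F^\times$, for $c\in G$, with the following properties at every $\alpha\in Y$.
\begin{enumerate}[label=(\roman*)]
\item $\sgn_\alpha(y_c)=\sgn_\alpha(g_c)$.
\item $v_\alpha(y_c)\geqslant 0$, and $v_\alpha(y_c)\equiv v_\alpha(g_c)$ modulo $v_\alpha(T)$.
\item If $\alpha\in Z_c$, then $v_\alpha(y_c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z_c$ is compact, there is a finite nonempty set $T_c\subset T$ such that at each $\alpha\in Z_c$ one of the elements $g_ct$, with $t\in T_c$, is a unit. Put
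\[
 y_c=\sum_{t\in T_c}\frac{g_ct}{1+(g_ct)^2}.
\]
At $\alpha\in Y$ every summand has the sign of $g_c$. This proves (i) and shows that $y_c\neq0$. By~\eqref{e.same-sign}, the value of $x/(1+x^2)$ is $\max(v_\alpha(x),-v_\alpha(x))$. Applying~\eqref{e.same-sign} once more,
\[
 v_\alpha(y_c)=\min_{t\in T_c}\,\max\bigl(v_\alpha(g_ct),\,-v_\alpha(g_ct)\bigr).
\]
Parts (ii) and (iii) follow, because $2\Gamma_\alpha\subset v_\alpha(T)$.
\end{proof}

Now let $F[G]$ be the group algebra of $G$, with basis $X_c$ and multiplication $X_cX_{c'}=X_{c+c'}$. Define $z_c\in F$ by
\begin{equation}\label{e.pfister}
 \prod_{b\in G}(1+y_bX_b)=\sum_{c\in G}z_cX_c .
\end{equation}
In \cite{HOR26}, a product of factors $1+X_b$ represents a Pfister form, and its support is a linear subspace. The weights in~\eqref{e.pfister} allow a single product to detect a subspace that varies with the place. At $\alpha\in Z$, the factors with $b\notin U_\alpha$ reduce to $1$, and the reduction of the product has support $U_\alpha$. The next lemma makes this precise and extends it to the other cosets of $U_\alpha$.

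\begin{lemma}\label{lem:z}
The elements $z_c$ are nonzero. For $\alpha\in Z$ put $w_\alpha(c)=v_\alpha(z_c)$. Then:
\begin{enumerate}[label=(\roman*)]
\item $w_\alpha(c)\geqslant 0$, $w_\alpha(0)=0$, and $w_\alpha(c)\equiv v_\alpha(g_c)$ modulo $v_\alpha(T)$.
\item $w_\alpha(c)=w_\alpha(c')$ if and only if $c+c'\in U_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S_c$ be the set of subsets of $G$ whose elements add up to $c$. It is nonempty, since it contains $\{c\}$. Expanding~\eqref{e.pfister} gives
\[
 z_c=\sum_{S\in\mathcal S_c}\ \prod_{b\in S}y_b .
\]
By Lemma~\ref{lem:y}(i), at every ordering in $Y$ each term has the sign of $g_c$. Hence $z_c\neq0$, and by~\eqref{e.same-sign}
\begin{equation}\label{e.w}
 w_\alpha(c)=\min_{S\in\mathcal S_c}\ \sum_{b\in S}v_\alpha(y_b).
\end{equation}
Part (i) follows from Lemma~\ref{lem:y}(ii) and the fact that $\emptyset\in\mathcal S_0$.

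For (ii), let $u\in U_\alpha$. Then $\alpha\in Z_u$, so $v_\alpha(y_u)=0$. Taking the symmetric difference with $\{u\}$ is a bijection from $\mathcal S_c$ to $\mathcal S_{c+u}$ that preserves the sums in~\eqref{e.w}. Thus $w_\alpha(c+u)=w_\alpha(c)$. Conversely, if $w_\alpha(c)=w_\alpha(c')$, then (i) gives $v_\alpha(g_{c+c'})\in v_\alpha(T)$, that is, $c+c'\in U_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Enlarging $T$ can only enlarge the subspaces $U_\alpha$. So we only have to lower the rank at the points of $Z$. If $Z$ is empty, take $f=1$. Assume from now on that $Z\neq\emptyset$.

By Lemma~\ref{lem:z}(ii), the ratio $z_c/z_{c'}$ is a unit at every point of the compact set $Z_{c+c'}$. Hence there is an integer $L\geqslant 1$ such that
\begin{equation}\label{e.L}
 |z_c/z_{c'}|_\alpha\leqslant L\qquad\text{for all }c,c'\in G\text{ and all }\alpha\in Z_{c+c'}.
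\end{equation}
Put $\Lambda=2L+1$, choose a bijection $\nu\colon G\to\{1,\dots,2^N\}$, and define
\[
 f=\sum_{c\in G}\frac{\Lambda^{\nu(c)}}{z_c}.
\]

\smallskip
{\bf Claim:} For every $\alpha\in Z$ there is a $c_0\in G\setminus U_\alpha$ such that $fz_{c_0}$ is a unit at $\alpha$.

\medskip
By Lemma~\ref{lem:z}, the function $w_\alpha$ takes exactly $2^r\geqslant 2$ values, one on each coset of $U_\alpha$. Its smallest value is $0$, taken on $U_\alpha$. So it attains its maximum on a single coset $A\neq U_\alpha$. Let $c_0$ be the element of $A$ with the largest $\nu(c_0)$. Then
\[
 \frac{fz_{c_0}}{\Lambda^{\nu(c_0)}}
 =1+\sum_{c\in A\setminus\{c_0\}}\Lambda^{\nu(c)-\nu(c_0)}\frac{z_{c_0}}{z_c}
 +\sum_{c\notin A}\Lambda^{\nu(c)-\nu(c_0)}\frac{z_{c_0}}{z_c}.
\]
Each term of the last sum has value $w_\alpha(c_0)-w_\alpha(c)>0$, so its standard part is $0$. For $c\in A$ we have $\alpha\in Z_{c+c_0}$. By~\eqref{e.L}, the first sum therefore has absolute value at most
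\[
 L\,(\Lambda^{-1}+\Lambda^{-2}+\cdots)=\frac{L}{\Lambda-1}=\frac12 .
\]
Hence the left side has standard part in $[1/2,3/2]$. This proves the Claim.

\medskip
In particular $f\neq 0$. Let $T'$ be either $\langle T,f\rangle$ or $\langle T,-f\rangle$, and let $\alpha\in Z\cap H(T')$. With $c_0$ as in the Claim, Lemma~\ref{lem:z}(i) gives
\[
 v_\alpha(g_{c_0})\equiv w_\alpha(c_0)=-v_\alpha(f)\pmod{v_\alpha(T)}.
\]
So $c_0$ lies in $U_\alpha(T')$ but not in $U_\alpha(T)$, and $\rk_{T'}(\alpha)\leqslant r-1$.
\end{proof}

Once the rank has reached zero, one further test decides any condition on the signs of the $g_i$.

\begin{lemma}\label{lem:rank-zero}
Suppose that $T$ has rank at most $0$, and let $E\subset\{\pm1\}^N$. Then there is an $f\in F^\times$ such that, for all $\alpha\in Y$,
\[
 \sgn_\alpha(f)=1\iff(\sgn_\alpha g_1,\dots,\sgn_\alpha g_N)\in E.
\]
\end{lemma}

\begin{proof}
We may assume $Y\neq\emptyset$. Apply Lemma~\ref{lem:y} with $r=0$, so that $Z_c=Y$ for all $c$. It gives elements $u_1,\dots,u_N$ that are units at every point of $Y$ and have the same signs there as $g_1,\dots,g_N$. By compactness there is an integer $L$ such that, for all $\alpha\in Y$, the point $(\lambda_\alpha(u_1),\dots,\lambda_\alpha(u_N))$ lies in
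\[
 K=\{x\in\R^N\mid 1/L\leqslant|x_i|\leqslant L\text{ for all }i\}.
\]
The set $K$ is a disjoint union of $2^N$ compact boxes, one for each sign vector. By the Weierstrass approximation theorem, some $P\in\Q[x_1,\dots,x_N]$ is positive on the boxes indexed by $E$ and negative on the others. Take $f=P(u_1,\dots,u_N)$. Since $\lambda_\alpha(f)=P(\lambda_\alpha(u_1),\dots,\lambda_\alpha(u_N))$, this element has the required signs.
\end{proof}

\section{Decision trees}\label{sec:trees}

\subsection{Fields}
Consider a family $(f_\omega)$ indexed by the words $\omega$ of length at most $s$ in the alphabet $\{\pm1\}$. For a word $\omega=\epsilon_1\cdots\epsilon_s$ of length $s$, let $\mathcal B_\omega$ be the system of $s+1$ inequalities
\begin{equation}\label{e.branch}
 \epsilon_1f_{\emptyset}>0,\quad \epsilon_2f_{\epsilon_1}>0,\quad\dots,\quad \epsilon_sf_{\epsilon_1\cdots\epsilon_{s-1}}>0,\quad f_\omega>0 .
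\end{equation}
These systems are mutually exclusive. They describe the accepting branches of a complete binary tree of depth $s+1$, which has $2^{s+1}-1$ internal nodes.

\begin{theorem}\label{thm:tree-field}
Let $F$ be a formally real field with $m_\alpha\leqslant s$ for all $\alpha\in\X_F$, and let $C\subset\X_F$ be constructible. Then there is a family $(f_\omega)$ in $F^\times$, indexed as above, such that an ordering lies in $C$ if and only if it satisfies one of the systems $\mathcal B_\omega$.
\end{theorem}

\begin{proof}
Choose $g_1,\dots,g_N\in F^\times$ whose signs determine membership in $C$. The group $T_\emptyset=F^{\times2}$ has rank at most $s$. Suppose that $\omega$ has length $k<s$ and that $T_\omega$ has been defined and has rank at most $s-k$. Let $f_\omega$ be the element given by Proposition~\ref{prop:key}, and put $T_{\omega\epsilon}=\langle T_\omega,\epsilon f_\omega\rangle$ for $\epsilon=\pm1$. Both groups have rank at most $s-k-1$.

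For $\omega$ of length $s$, the set $H(T_\omega)$ is defined by the first $s$ inequalities in~\eqref{e.branch}, and these $2^s$ sets partition $\X_F$. Since $T_\omega$ has rank at most $0$, Lemma~\ref{lem:rank-zero} gives an $f_\omega$ with $C\cap H(T_\omega)=H(f_\omega)\cap H(T_\omega)$.
\end{proof}

\begin{corollary}\label{cor:field}
Let $\st(F)=s<\infty$, and let $C\subset\X_F$ be constructible. Then $C$ is a disjoint union of at most $2^s$ basic sets. Moreover, $2^s\cdot\mathbf 1_C$ is the total signature of a sum of at most $2^s$ $s$-fold Pfister forms.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:tree-field} and Corollary~\ref{cor:m}(a). For the second, define each nonempty piece by $s$ inequalities and apply Proposition~\ref{prop:dictionary}(iii).
\end{proof}

\subsection{Varieties}
We first obtain a tree that is correct outside a subset of smaller dimension.

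\begin{lemma}\label{lem:generic}
Let $V\subset R^n$ be an algebraic set of dimension at most $d$, where $d\geqslant 0$, and let $S\subset V$ be semialgebraic. Then there are an algebraic set $W\subset V$ of dimension less than $d$ and polynomials $f_\omega$, indexed by the words of length at most $d$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item No $f_\omega$ has a zero on $V\setminus W$.
\item A point of $V\setminus W$ lies in $S$ if and only if it satisfies one of the $2^d$ systems $\mathcal B_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_1,\dots,V_k$ be the irreducible components of $V$, and put $F_i=R(V_i)$. Write $S\cap V_i$ as a Boolean combination of sign conditions on nonzero elements of $R[V_i]$. The same formula defines a constructible set $C_i\subset\X_{F_i}$. By Corollary~\ref{cor:m}(b) we can apply Theorem~\ref{thm:tree-field} to $C_i$ with $s=d$. We obtain elements $f^{(i)}_\omega\in F_i^\times$. After multiplying by squares, we may assume that they are represented by polynomials.

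Choose a polynomial $e_i$ that vanishes on $V_j$ for all $j\neq i$ but not identically on $V_i$, and put $f_\omega=\sum_ie_i^2f^{(i)}_\omega$. In $F_i$, the elements $f_\omega$ and $f_\omega^{(i)}$ differ by a nonzero square. So the single family $(f_\omega)$ describes every $C_i$.

Fix $i$, and consider the finite list consisting of the $f_\omega$ and the elements used to define $S\cap V_i$. Call an assignment of nonzero signs to this list \emph{bad} if the formula for $S\cap V_i$ and the disjunction of the systems $\mathcal B_\omega$ disagree on it. No ordering of $F_i$ realizes a bad assignment. By Lemma~\ref{lem:artin}, some proper algebraic subset $W_i\subset V_i$ contains all points of $V_i$ that realize a bad assignment. Enlarge $W_i$ to include the zeros on $V_i$ of the elements of the list. Then $W=W_1\cup\dots\cup W_k$ has the required properties.
\end{proof}

In what follows, $h$ denotes a nonnegative polynomial whose zero set is $W$. One can take the sum of the squares of a set of equations for $W$.

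\begin{theorem}\label{thm:tree-variety}
Let $V$ be an algebraic set of dimension at most $d$, where $d\geqslant 0$. Membership in any semialgebraic set $S\subset V$ can be decided by a decision tree of depth at most $d+2$ with at most $2^{d+2}-3$ internal nodes. In particular, $p(V)\leqslant 2^{d+2}-3$.
\end{theorem}

\begin{proof}
We use induction on $d$ and the notation of Lemma~\ref{lem:generic}. If $d=0$, then $W$ is empty and the single test $f_\emptyset>0$ suffices.

Let $d\geqslant1$. First test whether $h(x)>0$. If so, then $x\in V\setminus W$, and we use the tree of Lemma~\ref{lem:generic}, which has depth $d+1$. If not, then $x\in W$, and we use the tree for $S\cap W$ given by the induction hypothesis, which has depth at most $d+1$. The total depth is at most $d+2$. The number of internal nodes is at most
\[
 1+(2^{d+1}-1)+(2^{d+1}-3)=2^{d+2}-3. \qedhere
\]
\end{proof}

\section{Upper bounds on \texorpdfstring{$t$ and $\bar t$}{t and t-bar}}\label{sec:upper}

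The branches of the tree in Theorem~\ref{thm:tree-variety} are neither open nor closed in general, since they may lie in $W$. We repair this with Theorem~\ref{thm:Loj}.

\begin{theorem}\label{thm:upper}
Let $V$ be an algebraic set of dimension at most $d$, where $d\geqslant0$. Then

\smallskip
(a) $t(V)\leqslant 2^{d+1}-1$, and

\smallskip
(b) $\bar t(V)\leqslant 2^{d(d+1)/2}$.
\end{theorem}

\begin{proof}
We prove both parts by induction on $d$. Given $S\subset V$, let $W$, $f_\omega$ and $h$ be as in Lemma~\ref{lem:generic}. If $d=0$, then $W$ is empty and $S=V\cap\{f_\emptyset>0\}=V\cap\{f_\emptyset\geqslant0\}$. So assume $d\geqslant1$.

\smallskip
(a) Let $S$ be open in $V$. Adding the inequality $h>0$ to each system $\mathcal B_\omega$ expresses $S\setminus W$ as a union of $2^d$ basic open sets. By induction, $S\cap W$ is a union of at most $2^d-1$ basic open subsets of $W$. It therefore suffices to show that each such subset
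\[
 B=\{x\in W\mid q_1(x)>0,\dots,q_k(x)>0\}
\]
is contained in a basic open subset $B'$ of $V$ with $B'\subset S$.

The function $\varphi=\max(0,\min_jq_j)$ vanishes on $W\setminus S$, because $B\subset S$. By Theorem~\ref{thm:Loj}, we have $\varphi^M\leqslant qh$ on the closed set $V\setminus S$, for some odd $M$ and some positive polynomial $q$. Put
\[
 B'=\{x\in V\mid q_j(x)^M-q(x)h(x)>0\text{ for }j=1,\dots,k\}.
\]
Then $B'\cap W=B$. At a point of $B'$ every $q_j$ is positive and $\varphi^M=\min_jq_j^M>qh$. Such a point cannot lie in $V\setminus S$, so $B'\subset S$.

\smallskip
(b) Let $S$ be closed. By induction, $S\cap W$ is a union of $K=2^{d(d-1)/2}$ sets
\[
 D_i=\{x\in W\mid q_{ij}(x)\geqslant0\text{ for all }j\},\qquad i=1,\dots,K,
\]
some of which may be empty. The function $\varphi=\min_i\max\bigl(0,\max_j(-q_{ij})\bigr)$ vanishes on $S\cap W$. By Theorem~\ref{thm:Loj}, we have $\varphi^M\leqslant qh$ on $S$, with $M$ odd and $q$ a positive polynomial. For a word $\omega$ of length $d$ and an index $i$, let $E_{\omega,i}\subset V$ be the basic closed set defined by
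\[
 hf\geqslant0\ \text{ for each inequality $f>0$ of $\mathcal B_\omega$},\qquad q_{ij}^M+qh\geqslant0\ \text{ for all }j.
\]
We have $E_{\omega,i}\cap W=D_i$. Outside $W$, the first group of conditions is equivalent to $\mathcal B_\omega$, by Lemma~\ref{lem:generic}(i). Hence the sets $E_{\omega,i}$ are contained in $S$ and cover $S\cap W$.

Now let $x\in S\setminus W$. Then $x$ satisfies some $\mathcal B_\omega$. Let $i$ attain the minimum in the definition of $\varphi(x)$. For every $j$ we have $q_{ij}(x)^M\geqslant-\varphi(x)^M\geqslant-q(x)h(x)$, so $x\in E_{\omega,i}$. Thus $S$ is the union of $2^dK=2^{d(d+1)/2}$ basic closed sets.
\end{proof}

\begin{remark}
Combining part (a) with the Br\"ocker--Scheiderer theorem, we see that every open semialgebraic subset of a variety of dimension $d\geqslant1$ is a union of fewer than $2^{d+1}$ sets, each defined by $d$ strict inequalities.
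\end{remark}

\section{Lower bounds}\label{sec:lower}

We now use the dictionary in the opposite direction. The field $R(x_0)((x_1))\cdots((x_n))$ has one copy of $\F_2^n$ in its space of orderings for each ordering of $R(x_0)$. A given element has the same linear part on all of these copies. Consequently a basic set meets them in \emph{parallel} flats. The following lemma records this in terms of points.

\begin{lemma}\label{lem:points}
Let $f_1,\dots,f_k\in R[x_0,x_1,\dots,x_n]$ be nonzero. Then there are vectors $e_1,\dots,e_k\in\F_2^n$ with the following property. For every nonempty open interval $J\subset R$ there are signs $\sigma_j(J)=\pm1$ and points $P(J,\beta)\in R^{n+1}$, for $\beta\in\F_2^n$, such that
\begin{enumerate}[label=(\roman*)]
\item at $P(J,\beta)$ the coordinate $x_0$ lies in $J$, and $x_i$ has sign $(-1)^{\beta_i}$ for $1\leqslant i\leqslant n$;
\item at $P(J,\beta)$ the polynomial $f_j$ has sign $\sigma_j(J)(-1)^{\langle e_j,\beta\rangle}$.
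\end{enumerate}
\end{lemma}

\begin{proof}
View each $f_j$ as a polynomial in $x_1,\dots,x_n$ over $R[x_0]$. Give $x_1,\dots,x_n$ positive integer weights $\mu_1,\dots,\mu_n$ such that all monomials that occur have distinct weights. Let $c_j(x_0)\in R[x_0]$ be the coefficient of the monomial of least weight in $f_j$, and let $e_j$ be its exponent vector modulo $2$. Choose $a\in J$ at which no $c_j$ vanishes, and let $\sigma_j(J)$ be the sign of $c_j(a)$. Put
\[
 P(J,\beta)=\bigl(a,\,(-1)^{\beta_1}\delta^{\mu_1},\dots,(-1)^{\beta_n}\delta^{\mu_n}\bigr).
\]
For sufficiently small $\delta>0$, the term of least weight determines the sign of each $f_j$ at each of these points.
\end{proof}

\begin{proposition}\label{prop:t-lower}
For $d\geqslant2$ we have $t(R^d)\geqslant2^{d-2}$ and $\bar t(R^d)\geqslant2^{d-2}$.
\end{proposition}

\begin{proof}
Let $n=d-1$. Choose pairwise disjoint nonempty open intervals $J_u$, indexed by the nonzero vectors $u\in\F_2^n$. Let $x^u$ be the product of the $x_i$ with $u_i=1$, and consider the open set
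\[
 S=\bigcup_{u\neq0}\{x\in R^d\mid x_0\in J_u,\ x^u>0\}.
\]
Suppose $S=B_1\cup\dots\cup B_t$, where the $B_i$ are nonempty basic open sets. Apply Lemma~\ref{lem:points} to all the polynomials defining them. The point $P(J_u,\beta)$ lies in $S$ if and only if $\langle u,\beta\rangle=0$. So $S$ contains exactly $(2^n-1)2^{n-1}$ of these points.

Let $B$ be one of the $B_i$. Let $E\subset\F_2^n$ be the span of the vectors $e_j$ attached to the polynomials defining $B$, and put $k=\dim E$. For each $u$, the set $\{\beta\mid P(J_u,\beta)\in B\}$ is empty or a coset of $E^\perp$, and it is contained in $u^\perp$. If it is nonempty, then $E^\perp\subset u^\perp$, so $u\in E$. Hence $B$ contains at most
\[
 (2^k-1)\,2^{n-k}\leqslant2^n-1
\]
of our points. It follows that $t\geqslant2^{n-1}=2^{d-2}$.

For $\bar t$, replace $J_u$ by its closure and $x^u>0$ by $x^u\geqslant0$. In a description of this set by basic closed sets, we may delete every condition given by the zero polynomial. The remaining polynomials do not vanish at the points $P(J_u,\beta)$, so the same count applies.
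\end{proof}

\begin{proposition}\label{prop:p-lower}
For $d\geqslant2$ we have $p(R^d)\geqslant2^{d-1}$.
\end{proposition}

\begin{proof}
Let $n=d-1$, and choose pairwise disjoint nonempty open intervals $J_A$, indexed by the subsets $A\subset\F_2^n$. Let $S$ be the set of points for which there are $A$ and $\beta\in A$ with $x_0\in J_A$ and $(-1)^{\beta_i}x_i>0$ for $1\leqslant i\leqslant n$. Suppose membership in $S$ is determined by the signs of nonzero polynomials $f_1,\dots,f_p$, and apply Lemma~\ref{lem:points} to them.

We have $P(J_A,\beta)\in S$ if and only if $\beta\in A$. If $\sigma_j(J_A)=\sigma_j(J_{A'})$ for all $j$, then the $f_j$ have the same signs at $P(J_A,\beta)$ and $P(J_{A'},\beta)$ for every $\beta$, so $A=A'$. Thus $A\mapsto(\sigma_j(J_A))_j$ is injective, and $2^p\geqslant2^{2^n}$.
\end{proof}

\begin{proposition}\label{prop:depth}
Every decision tree for $\{x\in R^d\mid x_1>0,\dots,x_d>0\}$ has depth at least $d$.
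\end{proposition}

\begin{proof}
We may remove the tests given by the zero polynomial. Apply Lemma~\ref{lem:points} to the remaining ones, with $n=d$ and a dummy variable $x_0$, and fix an interval $J$. Each test becomes an affine function of $\beta\in\F_2^d$. The set of $\beta$ for which $P(J,\beta)$ reaches the same leaf as $P(J,0)$ is therefore a flat, whose codimension is at most the depth of the tree. This leaf accepts, and only $\beta=0$ gives a point of the orthant. So the codimension is $d$.
\end{proof}

Theorem~\ref{thm:main} now follows from Theorems~\ref{thm:tree-variety} and~\ref{thm:upper} and Propositions~\ref{prop:t-lower} and~\ref{prop:p-lower}.

\smallskip
We conclude with two questions that our arguments leave open. The first concerns closed sets, where the proof of Theorem~\ref{thm:upper}(b) multiplies the contributions of the strata instead of adding them.

\begin{question}
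Is $\bar t(V)$ bounded by $2^{O(d)}$ for algebraic sets $V$ of dimension $d$?
\end{question}

The second concerns Marshall's abstract spaces of orderings \cite{Mar96}. The bound~\eqref{e.tau} holds in that generality, whereas our proof of Proposition~\ref{prop:key} uses the addition of the field.

\begin{question}
In an abstract space of orderings of stability index $s$, is every constructible set a union of $O(2^s)$ basic sets?
\end{question}

\end{document}
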